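\documentclass[leqno]{amsart}
\usepackage[letterpaper,margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{IntroThm}{Theorem}
\renewcommand{\theIntroThm}{\Alph{IntroThm}}
\newtheorem{IntroCor}[IntroThm]{Corollary}
\theoremstyle{definition}
\newtheorem{Df}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
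\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ex}[1]{\langle #1\rangle_{\mathrm{ex}}}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator*{\colim}{colim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Stability conditions on Fukaya categories of hypersurfaces]{Stability conditions on the Fukaya categories of Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for every smooth Calabi--Yau hypersurface of dimension at least three in projective space, integration of the holomorphic volume form is the central charge of a Bridgeland stability condition on the derived Fukaya category.
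These stability conditions vary holomorphically over the universal cover of the whole space of smooth hypersurfaces.
This proves the existence part of the conjecture of Bridgeland and Joyce for these manifolds, in particular for all smooth quintic threefolds.
Our main tool is analytic continuation: we show that the components of any space of stability conditions are Stein manifolds.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}
Stability conditions on triangulated categories were introduced by Bridgeland \cite{Bri07}, following ideas of Douglas \cite{Dou02}.
A stability condition consists of an additive complex-valued function $Z$, the central charge, together with a class of semistable objects of each real phase.
Every object is required to have a Harder--Narasimhan filtration by semistable ones.
The theory rests on the fact that these structures deform.
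\begin{thm}[{\cite[Theorem 1.2]{Bri07}}]
The stability conditions on a triangulated category $\cT$ form a complex manifold $\Stab(\cT)$, on which the central charge gives local coordinates.
\end{thm}

The example behind the definition is symplectic.
Let $X$ be a compact Calabi--Yau manifold with holomorphic volume form $\Omega$.
It is conjectured that
\[
Z(L)=\int_L\Omega
\]
is the central charge of a stability condition on the derived Fukaya category of $X$.
This category does not depend on the complex structure, so the conjecture predicts a holomorphic map from the space of marked complex structures with volume form to a single stability manifold.
It grew out of \cite{Dou02} and \cite{TY02}, and is formulated in \cite{Bri09}, \cite[Conjecture 3.2]{Joy15} and \cite[\S3.1]{Smi18}.
Joyce's formulation has a second part, which describes the semistable objects by special Lagrangians.
We are concerned only with the first part, the existence of the stability condition.

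Such stability conditions are known for elliptic curves and for certain K3 surfaces, through mirror symmetry and \cite{Bri07,Bri08} (see \cite{SS20}).
They are also known in noncompact settings governed by quadratic differentials \cite{BS15,Smi15,HKK17}.
For strict Calabi--Yau manifolds of higher dimension, progress has come from the algebraic side of the mirror.
Li constructed stability conditions near the large volume limit, first on the quintic \cite{Li19} and then on all smooth projective varieties \cite{Li26}; see \cite{OAIb} for prescribed large volume charges on threefolds.
Gepner points for hypersurfaces were constructed in \cite{OAIa} and by Aravena--Liu--Tevelev \cite{ALT26}.
On the symplectic side, results of this kind correspond to neighborhoods of two special points of the moduli space: the large complex structure limit and the Fermat point.
We know of no earlier result that reaches the remaining complex structures.

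Fix $n\geq5$, and let $U$ be the space of forms $f$ of degree $n$ in $n$ variables for which $X_f=\{f=0\}\subseteq\PP^{n-1}$ is smooth.
Each $X_f$ carries the residue volume form $\Omega_f$.
Let $X$ be the Fermat hypersurface, and let $\widetilde U$ be the universal cover of $U$ based at the Fermat polynomial.
A point of $\widetilde U$ identifies the homology of $X_f$ with that of $X$.
We write $\cF(X)$ for the split-closed derived Fukaya category of $X$ over the Novikov field, as computed by Sheridan \cite{She15}.\footnote{Precisely, $\cF(X)$ is the category split-generated by Sheridan's Lagrangian spheres. See Remark~\ref{rmk:foundations} for the role of foundations and of sign conventions.}
In Section~\ref{sec:fukaya} we prove the following.
\begin{IntroThm}[\ref{thm:main}]\label{intro:main}
There is a holomorphic map $\widetilde U\to\Stab(\cF(X))$, $f\mapsto\sigma_f$, such that the central charge of $\sigma_f$ takes each Lagrangian brane $L$ to $\int_L\Omega_f$.
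Each $\sigma_f$ has the support property with respect to the primitive middle homology of $X$.
\end{IntroThm}
\begin{IntroCor}[\ref{cor:every}]
For every smooth hypersurface of degree $n\geq5$ in $\PP^{n-1}$ and every holomorphic volume form $\Omega$ on it, $L\mapsto\int_L\Omega$ is the central charge of a stability condition on its derived Fukaya category.
\end{IntroCor}

The deformation theorem moves a stability condition only a short distance, and the difficulty is to continue it along an arbitrary path in $U$.
We do so by means of a general property of stability manifolds, which we have not found in the literature.
Let $\rho(\sigma)$ be the best constant in the support property of $\sigma$.
\begin{IntroThm}[\ref{thm:stein}]\label{intro:stein}
For any triangulated category $\cT$, the function $-\log\rho$ on $\Stab(\cT)$ is plurisubharmonic, and $\rho$ is the distance to the boundary of $\Stab(\cT)$ over the space of central charges.
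Every connected component of $\Stab(\cT)$ is a Stein manifold.
\end{IntroThm}
Theorem~\ref{intro:stein} is a short consequence of the effective deformation theorem of \cite{BMS16,Bay19}.
Its use is that a holomorphic disc of stability conditions can be deformed for as long as its boundary circle can.
We apply it to discs of polynomials $f-s\ell$, with $\ell$ linear, on which the central charges are the exponential integrals $\int e^{f-s\ell}dx$.
When $|s|$ is large, the critical values are far apart and the stability condition is read off from an exceptional collection.
This gives the next result, in which $\cT$ is the category of maximally graded matrix factorizations of the Fermat polynomial.
\begin{IntroThm}[\ref{thm:exponential}]\label{intro:exp}
The central charges $\gamma\mapsto\int_\gamma e^f\,dx$ lift to a holomorphic map $\widetilde U\to\Stab(\cT)$.
\end{IntroThm}
The relation between exponential central charges and exceptional collections is taken from Halpern-Leistner's noncommutative minimal model program \cite{HL23}.
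Gluing results close to those of Section~\ref{sec:frames} appear in \cite{CP10,HLR25}, and \cite{Fan26} discusses the corresponding problem for Fukaya--Seidel categories of product type.
Our first disc is built from the one-variable case, which is due to Haiden--Katzarkov--Kontsevich \cite{HKK17}.

To deduce Theorem~\ref{intro:main} from Theorem~\ref{intro:exp}, we pass to the Fermat member of the mirror family, and from there to the generic member.
That stability conditions pass from a special fiber to a generic one is a known principle; see \cite[Theorem 5.14]{BMS26}.
We need the passage to be continuous, so we include a proof in Appendix~\ref{app:generic}.

\section{Notation}\label{sec:notation}
\subsection*{Stability conditions}
Let $\cT$ be a triangulated category, and let $v\colon K(\cT)\to\Gamma$ be a homomorphism to a nonzero lattice, with image of finite index.
When $\cT$ has a full exceptional collection we take $\Gamma=K(\cT)$.
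We fix a Euclidean norm on $\Gamma_\R$, give $\Hom(\Gamma,\C)$ the induced Hermitian norm, and write $\|E\|$ for $\|v(E)\|$.
A stability condition $\sigma=(Z,\cP)$ is always assumed to have $Z\in\Hom(\Gamma,\C)$ and to satisfy the support property of \cite{KS08}:
\[
\rho(\sigma):=\inf\left\{|Z(E)|/\|E\| \;:\; E\neq0\text{ is $\sigma$-semistable}\right\}>0.
\]
We write $\cZ\colon\Stab(\cT)\to\Hom(\Gamma,\C)$ for the projection.
For $w\in\C$, the stability condition $e^w\sigma$ is obtained by multiplying $Z$ by $e^w$ and adding $\Im w/\pi$ to all phases.

A \emph{lift} of a continuous map $B\to\Hom(\Gamma,\C)$ is a continuous factorization through $\cZ$.
Lifts of holomorphic maps are holomorphic.
Two lifts over a connected space which agree at one point are equal.
We refer to this as \emph{uniqueness of lifts}.

\subsection*{Hearts}
A \emph{heart} is the heart of a bounded t-structure, and $\ex{\,\cdot\,}$ denotes extension closure.
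A heart contained in another is equal to it.
In exceptional collections and semiorthogonal decompositions, morphisms go from earlier terms to later ones.
The following is a case of \cite[1.3.13--1.3.14]{BBD82}.
\begin{Lm}\label{lm:glue}
Let $\cT=\langle\cC_1,\dots,\cC_r\rangle$ be a semiorthogonal decomposition, and let $\cA_a\subseteq\cC_a$ be hearts of finite length with $\Hom^{\leq0}(\cA_a,\cA_{a'})=0$ for $a<a'$.
Then $\ex{\cA_1,\dots,\cA_r}$ is a heart of finite length, whose simple objects are those of the $\cA_a$.
\end{Lm}
We say that $Z$ is a \emph{$t$-charge} on a heart $\cA$ if it sends the nonzero objects of $\cA$ into $\R_{>0}\,e^{i\pi(t,t+1]}$.
If $\cA$ has finite length and finitely many simple objects, then a $t$-charge defines a stability condition with $\cP(t,t+1]=\cA$.
This depends continuously on $Z$ as long as the simple objects have phases in $(t,t+1)$.
\begin{Lm}\label{lm:tilt}
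Let $(Z,\cP)$ be a stability condition, let $\cA=\cP(t,t+1]$, and let $t\leq t'\leq t+1$.
If $Z$ is a $t'$-charge on a heart $\cB\subseteq\ex{\cA,\cA[1]}$, then $\cB=\cP(t',t'+1]$.
\end{Lm}
\begin{proof}
The heart $\cB$ is the tilt of $\cA$ at the torsion pair $(\cA\cap\cB,\cA\cap\cB[-1])$.
Nonzero objects of the first class have phase in $(t',t+1]$, and this class is closed under quotients, so it lies in $\cP(t',t'+1]$.
Dually, the second class lies in $\cP(t,t']$.
Hence $\cB\subseteq\cP(t',t'+1]$.
\end{proof}

\subsection*{Thimbles}
Throughout, $n\geq5$ and $\zeta=e^{2\pi i/n}$.
A polynomial $F$ of degree $n$ in $m$ variables is \emph{admissible} if its leading form has no critical point other than the origin.
We only need $m=1$ and $m=n$.
The groups $H_F=H_m(\C^m,\{\Re F\ll0\};\Z)$ form a local system on the space of admissible polynomials, and
\[
Z_F(\gamma)=\int_\gamma e^F\,dx_1\cdots dx_m\qquad(\gamma\in H_F)
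\]
is holomorphic in $F$.
We identify $H_{RF}=H_F$ for $R>0$.

Suppose that $F$ is Morse, meaning that its critical points are nondegenerate; critical values may coincide.
A \emph{graded critical point} is a pair $\xi=(x,\alpha)$ with $dF(x)=0$ and $e^{2\alpha}=(-2\pi)^m/\det\Hess F(x)$.
We put
\[
u(\xi)=F(x),\qquad \xi[1]=(x,\alpha+\pi i),\qquad \phi_\xi(R)=\Im(Ru(\xi)+\alpha)/\pi .
\]
We order $\C$ lexicographically, first by imaginary part and then by real part.
A \emph{row} is the set of graded critical points with a given value of $\Im u$.
We call $\eta$ \emph{lighter} than $\xi$ if $u(\xi)-u(\eta)\in\R_{>0}$.
We call $F$ \emph{generic} if distinct critical points lie in distinct rows.
For $F'$ near $F$, we write $\xi'=(x',\alpha')$ for the graded critical point of $F'$ near $\xi$.

Let $\gamma_\xi\in H_F$ be the Lefschetz thimble over the ray $u(\xi)-e^{-i\epsilon}\R_{\geq0}$, for small $\epsilon>0$.
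We use the following classical facts; see \cite{Pha85} and \cite{AGV88}.
The first of them fixes the orientation of $\gamma_\xi$.
\begin{enumerate}[(T1)]
\item As $R\to\infty$ we have $Z_{RF'}(\gamma_\xi)=R^{-m/2}e^{Ru(\xi')+\alpha'}(1+o(1))$, uniformly for $F'$ near $F$.
\item If the critical values of $F$ are distinct and $F'$ is near $F$, then $\gamma_{\xi'}-\gamma_\xi$ is a combination of the $\gamma_\eta$ with $\eta$ lighter than $\xi$.
\item The thimbles give a basis of $H_F$. Suitably normalized, the Seifert form $V$ is a flat bilinear form on $H_F$ with $V(\gamma_\xi,\gamma_\xi)=1$, and with $V(\gamma_\xi,\gamma_\eta)=0$ whenever $\xi,\eta$ lie over distinct critical points and $u(\eta)\leq u(\xi)$.
\item For sums of polynomials in separate variables, $H_F$, $V$, $Z_F$ and the thimbles are multiplicative, while $u$ and $\alpha$ are additive.
\end{enumerate}

\subsection*{Matrix factorizations}
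Let $\LL$ be the abelian group generated by $e_1,\dots,e_n,c$ subject to $ne_j=c$.
The element $h=e_1+\dots+e_n-c$ has order $n$, and we put $\LL'=\LL/\Z h$.
Giving $y_j$ degree $e_j$, we define the idempotent complete categories of graded matrix factorizations
\[
\cT_1=\MF^{\Z}(y^n),\qquad \cT_n=\MF^{\LL}\Big(\sum y_j^n\Big),\qquad \cD_S=\MF^{\LL'}\Big(S[y],\ \sum y_j^n+\psi\,y_1\cdots y_n\Big).
\]
Here $S$ is one of the $\C[\psi]$-algebras $\C[\psi]/(\psi)$, $\C[[\psi^{1/k}]]$ or $\overline{\C((\psi))}$.
We write $\cD_0$ in the first case and $\cD_{\mathrm{gen}}$ in the last.
In each category $\kk$ denotes the stabilization of the quotient by all the variables, and $(l)$ denotes the twist of the grading.
We have $(c)=[2]$.

The category $\cT_1$ is the derived category of the quiver $A_{n-1}$.
The category $\cT_n$ is its $n$-th tensor power: it is generated by external products, which satisfy the K\"unneth formula, and $\kk=\kk^{\boxtimes n}$ \cite{FU11,BFK14}.
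By Orlov's theorem \cite{Orl09}, in the relative and equivariant form of \cite{BFK19}, $\cD_S$ is the equivariant derived category of the smooth projective hypersurface $\{\sum y_j^n+\psi y_1\cdots y_n=0\}$ over $S$, for a group $(\Z/n)^{n-2}$.
This identification is compatible with base change.

\section{Pseudoconvexity}\label{sec:stein}
In this section $\cT$ is an arbitrary triangulated category.
We start from the effective form of the deformation theorem.
\begin{Thm}[{\cite[Proposition A.5]{BMS16}, \cite[Theorem 1.2]{Bay19}}]\label{thm:bayer}
Let $\sigma=(Z,\cP)$ be a stability condition.
Let $Q$ be a quadratic form on $\Gamma_\R$ which is negative definite on $\ker Z$ and nonnegative on the $\sigma$-semistable classes.
Let $W$ be the component containing $Z$ of the set of charges on whose kernel $Q$ is negative definite.
Then $\cZ$ restricts to a covering map from a neighborhood of $\sigma$ onto $W$, and $Q$ is nonnegative on the semistable classes of every point of this neighborhood.
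\end{Thm}
\begin{Lm}\label{lm:ball}
The map $\cZ$ has a section $s_\sigma$ through $\sigma$ over the open ball with center $Z$ and radius $\rho(\sigma)$.
For $\sigma'=s_\sigma(Z')$, the following hold.
\begin{enumerate}[(i)]
\item $\rho(\sigma')\geq\rho(\sigma)-\|Z'-Z\|$.
\item If $\|Z'-Z\|<\rho(\sigma)/2$, then $\rho(\sigma')\leq|Z'(E)|/\|E\|$ for every $\sigma$-semistable $E$.
\end{enumerate}
In particular, $\rho$ is continuous.
\end{Lm}
\begin{proof}
The form $Q(\gamma)=|Z(\gamma)|^2-\rho(\sigma)^2\|\gamma\|^2$ is negative definite on $\ker Z'$ for every $Z'$ in the ball.
Theorem~\ref{thm:bayer} gives the section, together with
\begin{equation}\label{eq:support}\tag{$\star$}
|Z(E')|\geq\rho(\sigma)\|E'\|\quad\text{for every $\sigma'$-semistable }E'.
\end{equation}
This implies (i).
In the situation of (ii), part (i) shows that the segment from $Z'$ to $Z$ lies in the ball of $\sigma'$.
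So $\sigma=s_{\sigma'}(Z)$, and (ii) is \eqref{eq:support} with the roles of $\sigma$ and $\sigma'$ exchanged.
\end{proof}
\begin{Thm}\label{thm:stein}
The function $-\log\rho$ is plurisubharmonic on $\Stab(\cT)$.
The number $\rho(\sigma)$ is the radius of the largest ball centered at $Z$ over which $\cZ$ has a section through $\sigma$.
Every connected component of $\Stab(\cT)$ is Stein.
\end{Thm}
\begin{proof}
Let $E$ be $\sigma$-semistable.
By Lemma~\ref{lm:ball}(ii), on the ball of radius $\rho(\sigma)/2$ the function $-\log\rho$ is bounded below by the pluriharmonic function $\log\|E\|-\log|Z'(E)|$.
So its mean over the boundary of any linear disc in this ball centered at $Z$ is at least $\log\|E\|-\log|Z(E)|$.
The ball does not depend on $E$, and the supremum of this quantity over $E$ is $-\log\rho(\sigma)$.
This proves the first claim.

Suppose that $s_\sigma$ extends to a ball of radius $r>\rho(\sigma)$, and choose $\lambda<1$ with $\rho(\sigma)<\lambda r$.
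We construct points $\sigma_k$ of this section, with charges $Z_k$ and constants $\rho_k$, starting from $\sigma_0=\sigma$.
Choose a $\sigma_k$-semistable $E$ with $|Z_k(E)|/\|E\|\leq\rho_k+(1-\lambda)\rho_k/3$.
There is a charge $Z_{k+1}$ at distance $\rho_k/3$ from $Z_k$ with $|Z_{k+1}(E)|=|Z_k(E)|-\|E\|\rho_k/3$.
Put $\sigma_{k+1}=s_{\sigma_k}(Z_{k+1})$.
Lemma~\ref{lm:ball}(ii) gives $\rho_{k+1}\leq\rho_k-\lambda\rho_k/3$.
The total distance traveled is therefore at most $\rho_0/\lambda<r$, so the $\sigma_k$ stay in a compact part of the section.
But $\rho_k\to0$, which contradicts the continuity and positivity of $\rho$.

A component of $\Stab(\cT)$ is thus an unramified Riemann domain over $\Hom(\Gamma,\C)$ on which minus the logarithm of the boundary distance is plurisubharmonic.
Such a domain is Stein by Oka's theorem \cite{Oka53}.
\end{proof}
We will use Theorem~\ref{thm:stein} through two extension principles.
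Let $\Delta\subseteq\C$ be the closed unit disc.
\begin{Cor}\label{cor:discs}
Let $Z\colon\Delta\times[0,1]\to\Hom(\Gamma,\C)$ be continuous, and holomorphic in the first variable.
Any lift over $(\Delta\times\{0\})\cup(\partial\Delta\times[0,1])$ extends to $\Delta\times[0,1]$.
\end{Cor}
\begin{proof}
Let $\delta>0$ be the minimum of $\rho$ over $\partial\Delta\times[0,1]$.
If the lift has been extended to $\Delta\times[0,t]$, then $\rho\geq\delta$ over $\Delta\times\{t\}$ by the maximum principle.
By Lemma~\ref{lm:ball} and the uniform continuity of $Z$, the lift extends over a further interval whose length does not depend on $t$.
It agrees with the given lift over $\partial\Delta$ by uniqueness of lifts.
\end{proof}
\begin{Cor}\label{cor:polydisc}
Let $Z\colon\C^n\to\Hom(\Gamma,\C)$ be holomorphic, and let $\sigma$ be a lift over the product of annuli $\{\epsilon\leq|b_j|\leq1\}$.
Suppose that for each $j$ there is a nonempty open set of values of the other coordinates for which the restriction of $\sigma$ to the circle $|b_j|=\epsilon$ extends to a lift over the disc $|b_j|\leq\epsilon$.
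Then $\sigma$ extends to a lift over $\Delta^n$.
The extension varies continuously with $Z$ and $\sigma$.
\end{Cor}
\begin{proof}
Embed the relevant component of $\Stab(\cT)$ as a closed submanifold of some $\C^N$, and expand $\sigma$ in a Laurent series.
For $k\geq0$, the integral $\oint b_j^k\,\sigma\,db_j$ is holomorphic in the other coordinates and vanishes on an open set, so it vanishes identically.
Hence no negative exponents occur, and Cauchy's formula extends $\sigma$ to the polydisc.
By the identity theorem, the extension takes values in the submanifold and lifts $Z$.
\end{proof}

\section{Frames}\label{sec:frames}
\subsection{Generalities}
In this section $\cT$ is a $\C$-linear triangulated category with a full exceptional collection and finite-dimensional graded Hom spaces.
We attach stability conditions to polynomials whose critical values are far apart.
\begin{Df}
A \emph{Morse family} is a continuous family $(F_b)_{b\in B}$ of admissible Morse polynomials over a manifold with corners, with flat isomorphisms $K(\cT)\cong H_{F_b}$ taking the Euler form $\chi$ to $V$.
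A \emph{frame} at $b$ assigns to each graded critical point $\xi$ of $F_b$ an exceptional object $E_\xi$ of class $\gamma_\xi$, up to isomorphism, so that:
\begin{itemize}
\item $E_{\xi[1]}=E_\xi[1]$, and the $E_\xi$ generate $\cT$;
\item $\Hom^*(E_\xi,E_\eta)=0$ whenever $\xi,\eta$ lie over distinct critical points and $u(\eta)\leq u(\xi)$.
\end{itemize}
We write $\cT_{<\xi}$ for the subcategory generated by the $E_\eta$ with $\eta$ lighter than $\xi$.
A choice of frame at each point of $B$ is \emph{coherent} if, for every $b$ and all $b'$ near $b$, the objects $E_{\xi'}$ and $E_\xi$ are isomorphic in $\cT/\cT_{<\xi}$.
\end{Df}
The next lemma is the usual action of the braid group by mutations.
\begin{Lm}\label{lm:transport}
Suppose that each $F_b$ has distinct critical values.
Then the frames form a covering space of $B$ whose sections are the coherent choices.
\end{Lm}
\begin{proof}
Fix a frame at $b$, regarded as an exceptional collection.
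For $b'$ near $b$, the order of the critical values changes only within the rows of $F_b$.
Realize this change by adjacent transpositions, each time keeping the lighter object and mutating the other.
That is, in a pair $(E,E')$ replace either $E'$ by $\Cone(\Hom^*(E,E')\otimes E\to E')$, or $E$ by $\Cone(E\to\Hom^*(E,E')^\vee\otimes E')[-1]$.
This preserves each $\cT_{<\xi}$.
It yields a full exceptional collection $(E_{\xi'})$ in the new order, with $E_{\xi'}\cong E_\xi$ in $\cT/\cT_{<\xi}$.

Such a collection is unique.
Indeed, by induction we may assume that the $E_{\eta'}$ with $\eta$ lighter than $\xi$ are determined.
Together with $E_{\xi'}$ they form a full exceptional collection, in a prescribed order, of the subcategory generated by $\cT_{<\xi}$ and $E_\xi$.
This determines $E_{\xi'}$ up to shift, and its image in the quotient determines the shift.
In the same way, the classes $[E_{\xi'}]$ are determined by their congruences and their semiorthogonality for $\chi$.
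By (T2) and (T3) they are the $\gamma_{\xi'}$.

Exchanging the two orders shows that we have a bijection between the frames at $b$ and those at $b'$.
The rows of $F_{b'}$ refine those of $F_b$, and within them the relation ``lighter'' is unchanged.
So uniqueness shows that the frames obtained from one frame at $b$ are coherent near $b$.
\end{proof}
In the following proposition the critical values are allowed to collide.
\begin{Prop}\label{prop:asymptotic}
Let $B$ be a compact Morse family with a coherent choice of frames, and suppose that $F_b$ is generic for a dense set of $b$.
Then for some $R_0$ the charges $Z_{RF_b}$ have a lift $\sigma_{b,R}$ over $B\times[R_0,\infty)$ with the following properties.
\begin{enumerate}[(i)]
\item If $F_b$ is generic, then for $R\gg0$ each $E_\xi$ is semistable of phase $\phi_\xi(R)+o(1)$.
\item The Harder--Narasimhan phases of any fixed object are $O(R)$, uniformly in $b$.
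\end{enumerate}
For generic $F_b$, property \textup{(i)} and the central charge determine $\sigma_{b,R}$ for $R\gg0$.
\end{Prop}
\begin{proof}
Let $N$ be the number of critical points.
Call $t\in\R$ \emph{safe} for $(b,R)$ if its distance from every $\phi_\xi(R)$ exceeds $1/(3N)$.
Safe values exist and are stable under adding integers.
A safe value selects a set $g$ containing one grading of each critical point, namely the one with $\phi_\xi(R)\in(t,t+1)$.

Suppose that $F_b$ is generic and $R\gg0$.
Relative to a fixed choice of gradings, the set $g$ shifts $\xi$ by $t-R\Im u(\xi)/\pi+O(1)$.
Therefore
\begin{equation}\label{eq:ext}\tag{$\star\star$}
\Hom^{\leq0}(E_\xi,E_\eta)=0\quad\text{for distinct }\xi,\eta\in g.
\end{equation}
By Lemma~\ref{lm:glue} these objects generate a heart.
If (i) holds, this heart is contained in $\cP(t,t+1]$ and so equals it.
This proves the last assertion.

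We now construct the lift near an arbitrary $b\in B$.
The rows of $F_b$ give a semiorthogonal decomposition $\cT=\langle\cC_1,\dots,\cC_r\rangle$.
Each $\cC_a$ is filtered by admissible subcategories according to increasing $\Re u$.
Each layer of this filtration is generated by mutually orthogonal exceptional objects, namely the $E_\xi$ with one given critical value.
For any choice of gradings $g$, give each layer the heart generated by its $E_\xi$ with $\xi\in g$.
Recollement \cite[1.4.10]{BBD82} glues these to a heart $\cA_a(g)\subseteq\cC_a$.
Recollement respects inclusions of aisles, so if $g'$ is obtained from $g$ by shifts lying between $k$ and $k'$, then
\begin{equation}\label{eq:range}\tag{$\dagger$}
\cA_a(g')\subseteq\ex{\cA_a(g)[k],\dots,\cA_a(g)[k']}.
\end{equation}

By \cite[1.4.23--1.4.26]{BBD82}, the heart $\cA_a(g)$ has finite length and its simple objects are the intermediate extensions $S_\xi$, for $\xi\in g$.
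They fit into triangles
\[
\tau_{\leq0}\,i^!E_\xi\to E_\xi\to S_\xi,
\]
where $i^!$ is right adjoint to the inclusion of $\cT_{<\xi}$.
Let $\ell(E)$ be the total length of the cohomology objects of $E$.
This function is subadditive in triangles and invariant under shifts, and $\ell(E_\xi)\leq1+\ell(i^!E_\xi)$.
Up to shift, $i^!E_\xi$ is a fixed iterated extension of lighter members of the frame.
By induction, all these lengths are bounded independently of $g$.
It follows that $[S_\xi]-\gamma_\xi$ is a combination of lighter $\gamma_\eta$, with coefficients bounded independently of $g$.

Now let $b'$ be near $b$, let $R$ be large, and let $g$ be selected by a value $t$ that is safe for $(b',R)$.
The shifts in one row exceed those in any higher row by an amount that tends to infinity with $R$, uniformly in $b'$.
By \eqref{eq:range} and Lemma~\ref{lm:glue}, the $\cA_a(g)$ generate a heart $\cA(g)$ of finite length.
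By (T1) and the bound on the coefficients,
\[
Z_{RF_{b'}}(S_\xi)=R^{-m/2}e^{Ru(\xi')+\alpha'}(1+o(1)).
\]
So $Z_{RF_{b'}}$ is a $t$-charge on $\cA(g)$, and it defines a stability condition $\sigma_{b',R}$.
This does not depend on the safe value $t$, by \eqref{eq:range} and Lemma~\ref{lm:tilt}.
It is continuous in $(b',R)$ because safety is an open condition.
Property (ii) follows from \eqref{eq:range}.

Suppose that $F_{b'}$ is generic and $R\gg0$.
We claim that $S_\xi=E_{\xi'}$ for $\xi\in g$, which gives (i).
By coherence, the two objects have the same image in $\cT/\cT_{<\xi}$.
By induction and \eqref{eq:ext}, there is no morphism of degree $\leq0$ in either direction between $E_{\xi'}$ and a simple object of $\cT_{<\xi}$.
These conditions characterize the intermediate extension \cite[1.4.24]{BBD82}.

Finally, cover $B$ by finitely many compact neighborhoods, each contained in the domain of one of these local lifts.
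The intersection of two of them is covered by finitely many connected open sets on which both lifts are defined.
Each such set contains a generic point, where the two lifts agree for $R\gg0$.
By uniqueness of lifts they agree throughout, so they patch.
\end{proof}

\subsection{The one-variable case}
Let $P$ be a polynomial of degree $n$ in one variable with positive leading coefficient.
An \emph{arc} is an embedded line in $\C$ joining two different sectors in which $\Re P\to-\infty$.
A \emph{grading} of an arc is a continuous choice of $\arg dx$ along it, for one of its two orientations.
\begin{Thm}[{\cite[\S5, \S6.2]{HKK17}}]\label{thm:HKK}
The indecomposable objects of $\cT_1$ correspond to the isotopy classes of graded arcs, and this identifies $K(\cT_1)$ with $H_P$.
The charges $Z_P$ have a lift $\tau_P$.
Its stable objects of phase $\phi$ are the graded arcs along which $\Im P+\arg dx$ is identically $\pi\phi$.
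\end{Thm}
The twist $(1)$ is the inverse Auslander--Reiten translation.
It acts by the rotation $x\mapsto\zeta x$, adding $2\pi/n$ to gradings.
We normalize the correspondence so that $\kk$ is the arc joining the directions $\arg x=\pm\pi/n$.
Recall that $\cT_1$ has finitely many indecomposable objects up to shift.
They are exceptional, and each is determined up to an even shift by its class.
All hearts of $\cT_1$ have finite length.
\begin{Lm}\label{lm:saddle}
Let $P$ be Morse and generic, and let $\xi=(x,\alpha)$ be a graded critical point.
Grade the arc $\gamma_\xi$ so that $\arg dx=\Im\alpha$ at $x$.
For $R\gg0$, the corresponding object is $\tau_{RP}$-stable of phase $\phi_\xi(R)+o(1)$.
\end{Lm}
The proof is an elementary estimate, given in Appendix~\ref{app:saddle}.
We apply the lemma to $P_b=x^n-bx$, which is Morse with distinct critical values for $b\neq0$.
\begin{Prop}\label{prop:one}
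The polynomials $P_b$ form a Morse family over $\C^\times$, which has a coherent choice of frames with the following properties.
\begin{enumerate}[(i)]
\item If $P_b$ is generic, then for $R\gg0$ each $E_\xi$ is $\tau_{RP_b}$-semistable of phase $\phi_\xi(R)+o(1)$.
\item If $P_b$ is generic, then $E_{(x,\alpha)}(1)$ is the member $E_{(\zeta x,\alpha+2\pi i/n)}$ of the frame at $\zeta^{-1}b$.
\item The $\tau_{RP_b}$-phases of any fixed object are $O(1+R|b|^{n/(n-1)})$, for all $b\in\C$ and $R>0$.
\end{enumerate}
\end{Prop}
\begin{proof}
Choose $b_0$ with $P_{b_0}$ generic, and consider the objects given by Lemma~\ref{lm:saddle}.
They do not depend on $R$, and the differences of their phases tend to infinity.
So they form an exceptional collection, ordered by $\Im u$.
It has length $n-1$, and is therefore full.
Both $\chi$ and $V$ are unitriangular in this basis.
The symmetrization of each is the form of the root lattice $A_{n-1}$, whose roots are the arcs.
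Hence $\chi=V$, and we have a frame at $b_0$.

Lemma~\ref{lm:transport} extends this frame coherently over the universal cover of $\C^\times$.
Over any compact disc in the cover containing $b_0$, the lift of Proposition~\ref{prop:asymptotic} agrees with $\tau_{RP_b}$ at $b_0$ for $R\gg0$, and hence everywhere.
So (i) holds on the cover.
Property (i) and the class $\gamma_\xi$ determine the indecomposable object $E_\xi$.
The frames therefore descend to $\C^\times$, and (ii) follows because the description of stable objects in Theorem~\ref{thm:HKK} is compatible with rotation.

For (iii), rescaling $x$ by a positive number does not change phases.
Put $R'=R|b|^{n/(n-1)}$.
If $R'$ is large, rescale $RP_b$ to $R'P_{b/|b|}$ and apply Proposition~\ref{prop:asymptotic}(ii) to the unit circle.
If $R'$ is bounded, rescale $RP_b$ to $P_{b'}$ with $b'$ bounded, and use compactness.
\end{proof}

\section{Continuation}\label{sec:continuation}
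We now work with $\cT_n$.
Let $f_0=\sum x_j^n$, and for $b\in\C^n$ let $F_b=f_0-b\cdot x=\sum P_{b_j}(x_j)$.
By (T4) and the K\"unneth formula, the $F_b$ form a Morse family over $(\C^\times)^n$.
The external products of the frames of Proposition~\ref{prop:one} are frames, because our order on $\C$ is compatible with addition.
They are coherent, because replacing one factor by a lighter one makes a product lighter.
The twist $(e_j)$ acts on $K(\cT_n)=H_{f_0}$ by $x_j\mapsto\zeta x_j$.
Thus $(h)$ acts by $x\mapsto\zeta x$.
\begin{Prop}\label{prop:fermat}
There are $\epsilon>0$, $R_0$ and a lift $\sigma_{b,R}$ of $Z_{RF_b}$ over $\Delta^n\times[R_0,\infty)$ which agrees over $A=\{\epsilon\leq|b_j|\leq1\}$ with the lift of Proposition~\ref{prop:asymptotic}.
The stability condition $\sigma_{0,R}$ is invariant under $(h)$.
\end{Prop}
\begin{proof}
We verify the hypothesis of Corollary~\ref{cor:polydisc}.
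By symmetry it is enough to treat $j=1$.
Let $(b_2,\dots,b_n)$ range over a small closed ball, with $1/2<|b_j|<1$, on which $G=\sum_{j\geq2}P_{b_j}(x_j)$ is generic.
Let $\delta>0$ be a lower bound for the differences of the imaginary parts of its critical values.
Choose one grading $\eta$ of each critical point of $G$, and let $E_\eta$ be the corresponding external product.
Then $\cT_n$ has a semiorthogonal decomposition into the subcategories $\cT_1\boxtimes E_\eta$, ordered by $\Im u(\eta)$.
By (T1) we can write $Z_{RG}(E_\eta)=e^{w_\eta}$ with $\Im w_\eta/\pi=\phi_\eta(R)+o(1)$.
For $|b_1|\leq\epsilon$, equip $\cT_1\boxtimes E_\eta$ with the stability condition $e^{w_\eta}\tau_{RP_{b_1}}$, and call its slicing $\cP_\eta$.
Its central charge is the restriction of $Z_{RF_b}$.

By Proposition~\ref{prop:one}(iii), each indecomposable object of $\cP_\eta(t,t+1]$ has the form $(E\boxtimes E_\eta)[k]$, where $E$ belongs to a fixed finite list and
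\[
|k-t+R\Im u(\eta)/\pi|\leq C(1+R\epsilon^{n/(n-1)}).
\]
Choose $\epsilon<1/2$ with $2\pi C\epsilon^{n/(n-1)}<\delta$.
For large $R$, Lemma~\ref{lm:glue} then applies to the hearts $\cP_\eta(t,t+1]$ for every $t$, and $Z_{RF_b}$ is a $t$-charge on the glued heart.
By Lemma~\ref{lm:tilt}, the resulting stability condition does not depend on $t$.
In particular, the semistable objects of each piece remain semistable with the same phase.
Taking $t$ different from all phases shows that it is continuous in $(b,R)$.
On the circle $|b_1|=\epsilon$ it has property (i) of Proposition~\ref{prop:asymptotic}, by Proposition~\ref{prop:one}(i).
So it agrees there with the lift over $A$, and Corollary~\ref{cor:polydisc} gives the extension.

Since $(e_1+\dots+e_n)=(h)[2]$, Proposition~\ref{prop:one}(ii) shows that for general $b$ the twist $(h)$ takes $E_{(x,\alpha)}$ to the member $E_{(\zeta x,\alpha)}$ of the frame at $\zeta^{-1}b$.
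Also $Z_{RF_{\zeta^{-1}b}}(E(h))=Z_{RF_b}(E)$, because $x\mapsto\zeta x$ preserves $dx_1\cdots dx_n$.
So $(h)$ takes $\sigma_{b,R}$ to $\sigma_{\zeta^{-1}b,R}$ for general $b\in A$ and $R\gg0$.
By uniqueness of lifts, it does so for all $(b,R)$.
\end{proof}
For $f\in\widetilde U$, parallel transport identifies $H_f$ with $H_{f_0}=K(\cT_n)$.
\begin{Thm}\label{thm:exponential}
The map $f\mapsto Z_f$ has a lift $\widetilde U\to\Stab(\cT_n)$, whose values are invariant under $(h)$.
\end{Thm}
\begin{proof}
Homogeneity gives $Z_{Rf}=R^{-1}Z_f$ for $f\in U$.
So $\sigma_0:=R\,\sigma_{0,R}$ has central charge $Z_{f_0}$, and by uniqueness of lifts it does not depend on $R$.
By the monodromy theorem, it suffices to continue $\sigma_0$ along every path $(f_t)_{t\in[0,1]}$ in $U$ starting at $f_0$.

For any $f\in U$ and general $b$, the polynomial $f-b\cdot x$ is Morse with distinct critical values.
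Indeed, the gradient of $f$ is a finite map, and the critical value at a critical point $x(b)$ has differential $-x(b)\cdot db$, so different branches are different functions.
The good pairs $(f,b)$ thus form an open subset of $U\times\C^n$ with nonempty connected fibers over $U$.
After reparametrizing the path, we may choose $b_t$ continuously so that $(f_t,b_t)$ is good and $b_0\in A$.

Consider $F_{s,t}=f_t-s\,b_t\cdot x$ for $(s,t)\in\Delta\times[0,1]$.
Its critical values are those of $F_{1,t}$ multiplied by $s^{n/(n-1)}$.
So $\partial\Delta\times[0,1]$ is a Morse family with distinct critical values, in which the generic polynomials are dense.
Over $\partial\Delta\times\{0\}$ we have the coherent product frames.
By Lemma~\ref{lm:transport} and the homotopy lifting property of covering spaces, they extend coherently over $\partial\Delta\times[0,1]$.
For large $R$, Proposition~\ref{prop:asymptotic} lifts $Z_{RF_{s,t}}$ over this cylinder.
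At $t=0$ this lift agrees with $\sigma_{sb_0,R}$, which by Proposition~\ref{prop:fermat} is defined for all $s\in\Delta$.
Corollary~\ref{cor:discs} now gives a lift over $\Delta\times[0,1]$.
Its restriction to $s=0$, multiplied by $R$, is the desired continuation.

The map $x\mapsto\zeta x$ preserves every $f\in U$ and the form $dx_1\cdots dx_n$, so each $Z_f$ is invariant under $(h)$.
Since $\sigma_0$ is invariant, so is the whole lift.
\end{proof}

\section{The Fukaya category}\label{sec:fukaya}
\subsection{The mirror family}
Let $q\colon\cT_n\to\cD_0$ be the functor which coarsens the grading from $\LL$ to $\LL'$.
It has a two-sided adjoint $\iota$, with $\iota q(E)=\bigoplus_{k=0}^{n-1}E(kh)$.
The functor $\iota$ exhibits $\cD_0$ as the category of $\Z/n$-equivariant objects for the action of $(h)$.
Put $v(E)=[\iota E]$, and let $\Gamma$ be the lattice of $(h)$-invariants in $K(\cT_n)$.
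We use the standard construction of stability conditions on equivariant categories.
\begin{Thm}[\cite{Pol07}, \cite{MMS09}, {\cite[\S4]{PPZ23}}]\label{thm:induce}
If $(Z,\cP)\in\Stab(\cT_n)$ is invariant under $(h)$, then $(Z\circ\iota,\iota^{-1}\cP)$ is a stability condition on $\cD_0$.
It depends continuously on $(Z,\cP)$.
\end{Thm}
Every object of $\cD_{\mathrm{gen}}$ has a \emph{model} $E$ over some $\C[[\psi^{1/k}]]$.
The class of the special fiber $E_0$ does not depend on the model.
This defines a specialization map $\spe\colon K(\cD_{\mathrm{gen}})\to K(\cD_0)$, which preserves $\chi$ and takes $\kk(l)$ to $\kk(l)$.
The $\kk(l)$ generate $K(\cT_n)$, so $v\circ\spe$ has image of finite index in $\Gamma$.
We use it to define $\Stab(\cD_{\mathrm{gen}})$.
\begin{Thm}\label{thm:generic}
There is a continuous map $\Stab(\cD_0)\to\Stab(\cD_{\mathrm{gen}})$ which commutes with $\cZ$.
\end{Thm}
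We prove Theorem~\ref{thm:generic} in Appendix~\ref{app:generic}.

\subsection{Periods}
Let $X=X_{f_0}$, let $D\subseteq X$ be the union of the coordinate hyperplane sections, and let $r_j$ be the automorphism $x_j\mapsto\zeta x_j$.
For $l=\sum l_je_j\in\LL$, write $r^l=\prod r_j^{l_j}$.
The volume form $\Omega_f$ is the residue of $\varpi/f$, where $\varpi$ is the contraction of $dx_1\cdots dx_n$ with the Euler vector field.

Sheridan's immersed sphere \cite[\S2.2]{She11} lies in the hyperplane $\sum z_j=0$ of $\PP^{n-1}$.
It is obtained from the sphere of real unit vectors by a small push in the imaginary direction, which passes each wall $z_j=0$ on the same side.
Its lifts to $X$ under $z_j=x_j^n$ are Lagrangian spheres.
Letting the push tend to zero shows that they are homotopic in $X$ to the translates $r^l\Sigma$ of
\[
\Sigma=\{[x]\in X \;:\; x_j\in e^{\pi i/2n}\R_{\geq0}\cup e^{-\pi i/2n}\R_{\geq0}\text{ for all }j\}.
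\]
Let $\Lambda$ be the universal Novikov field over $\C$.
We let $\cF(X)$ be the triangulated category split-generated by these spheres in the Fukaya category of $X$ relative to $D$, with coefficients extended to $\Lambda$.
\begin{Thm}[{\cite[\S1.2, \S1.4]{She15}}]\label{thm:HMS}
There is an element $\psi\in\Lambda$, transcendental over $\C$, and an exact equivalence
\[
\cF(X)\cong\MF^{\LL'}\Big(\Lambda[y],\ \sum y_j^n+\psi\,y_1\cdots y_n\Big).
\]
It takes graded spheres $L_l$ to the objects $\kk(l)$.
The sphere $L_{l+e_j}$ is the image of $L_l$ under a fixed graded lift of $r_j$ or of $r_j^{-1}$.
\end{Thm}
\begin{Rmk}\label{rmk:foundations}
Sheridan shows that his spheres split-generate the full Fukaya category, granted the foundational properties of that category listed in \cite{She15}.
Those properties are needed only to know that every brane belongs to $\cF(X)$.
They are not used in Theorem~\ref{thm:HMS} or in our arguments.
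By a \emph{Lagrangian brane} we mean an object of $\cF(X)$ given by a closed graded Lagrangian with a brane structure of rank one.
All we use about branes is that $\chi(L,L')$ is the intersection number $L\cdot L'$, up to a sign depending only on $n$.

As in \cite{Joy15}, the shift $[1]$ raises the phase of a Lagrangian by one.
Under the opposite convention, all periods below should be replaced by their complex conjugates.
\end{Rmk}
The $n$-th power of the graded lift in Theorem~\ref{thm:HMS} is $(c)=[2]$.
A graded lift of $r_j^{\pm1}$ raises phases by $k\pm2/n$ for some integer $k$, so $nk\pm2=2$.
As $n\geq5$, the sign is $+$ and $k=0$.
The lift therefore respects the orientations given by the gradings, and $[L_l]=[r^l\Sigma]$ for a suitable orientation of $\Sigma$.
\begin{Lm}\label{lm:periods}
There is a constant $\kappa\neq0$ such that, for all $l\in\LL$ and $f\in\widetilde U$, the object $\kk(l)$ of $\cT_n$ satisfies
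\[
Z_f(\kk(l))=\kappa\int_{L_l}\Omega_f.
\]
Moreover, $[\iota q\kk(l)]\mapsto[L_l]$ defines an isomorphism $\Gamma_\QQ\cong H_{n-2}(X;\QQ)_{\mathrm{prim}}$.
\end{Lm}
\begin{proof}
For $\theta\in[0,\pi]$, let $C_\theta\subseteq\C^n$ be the $n$-th power of the path $e^{-i\theta/n}\R_{\geq0}\cup e^{i\theta/n}\R_{\geq0}$.
Let $S_\theta$ be the $(n-1)$-cycle in $\PP^{n-1}$ given by the link of this cone.
Up to a fixed sign, the class of $\kk(l)$ is $r^lC_\pi$.
For $f$ near $f_0$ we have $\Re f<0$ on the link of $r^lC_\pi$, and integrating along rays gives
\[
Z_f(r^lC_\pi)=-\frac1n\int_{r^lS_\pi}\frac{\varpi}{f}.
\]
The cycle $S_0$ is zero, since the two halves of the path cancel.
So the $S_\theta$ sweep out an $n$-chain with boundary $S_\pi$.
In the real coordinates $z_j=\pm|x_j|^n$ on $C_\theta$ we have
\[
f_0=\cos\theta\sum|z_j|+i\sin\theta\sum z_j.
\]
Hence this chain meets $X$ exactly where $\theta=\pi/2$ and $\sum z_j=0$.
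That locus is $\Sigma$, and the intersection is topologically transverse.
It follows that $S_\pi$ is homologous in $\PP^{n-1}\setminus X$ to the Leray tube over $\pm\Sigma$, and likewise for the translates.
The residue formula gives the first claim near $f_0$, and analytic continuation gives it on $\widetilde U$.

The boundary map identifies $H_{f_0}$ with the middle homology of $\{f_0=-1\}$.
This hypersurface is a cyclic cover of $\PP^{n-1}\setminus X$, whose deck group is generated by $x\mapsto\zeta x$.
So $\Gamma_\QQ\cong H_{n-1}(\PP^{n-1}\setminus X;\QQ)$, with $[\iota q\kk(l)]$ going to $\pm n\,[r^lS_\pi]$.
The tube map is an isomorphism from the primitive homology onto this group \cite{Gri69}, and Lagrangian classes are primitive.
This gives the second claim.
\end{proof}
\begin{Thm}\label{thm:main}
There is a holomorphic map $\widetilde U\to\Stab(\cF(X))$, $f\mapsto\sigma_f$, such that the central charge of $\sigma_f$ takes each Lagrangian brane $L$ to $\int_L\Omega_f$.
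Here $\Stab(\cF(X))$ is formed with respect to a lattice in $H_{n-2}(X;\QQ)_{\mathrm{prim}}$, and the class of a brane in this lattice is its homology class.
\end{Thm}
\begin{proof}
The fields $\Lambda$ and $\overline{\C((\psi))}$ are algebraically closed of characteristic zero, and both have the cardinality of the continuum.
So there is an isomorphism between them matching the two transcendental elements called $\psi$.
By Theorem~\ref{thm:HMS}, we obtain an exact equivalence $\cF(X)\cong\cD_{\mathrm{gen}}$ which preserves $\chi$ and takes $L_l$ to $\kk(l)$.
Theorems~\ref{thm:exponential}, \ref{thm:induce} and~\ref{thm:generic} together lift the holomorphic map $f\mapsto Z_f|_\Gamma$ to $\Stab(\cF(X))$.
Multiply this lift by $(n\kappa)^{-1}$.
By Lemma~\ref{lm:periods}, its central charge becomes integration of $\Omega_f$ on $\Gamma_\QQ\cong H_{n-2}(X;\QQ)_{\mathrm{prim}}$.

It remains to show that the class $v(\spe L)$ of a brane is its homology class.
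This holds for the $L_l$ by definition.
In general, write $[L]=\sum a_l[L_l]$ in rational homology, and consider $y=L-\sum a_lL_l$ in $K(\cF(X))_\QQ$.
Since $\chi$ is given by intersection numbers, for every $l$ we have
\[
0=\chi(L_l,y)=\chi(q\kk(l),\spe y)=\chi(\kk(l),v(\spe y)).
\]
The $\kk(l)$ span $K(\cT_n)$, on which $\chi$ is nondegenerate.
Hence $v(\spe y)=0$, as required.
\end{proof}
\begin{Cor}\label{cor:every}
Let $Y\subseteq\PP^{n-1}$ be a smooth hypersurface of degree $n\geq5$, and let $\Omega$ be a holomorphic volume form on $Y$.
Then $L\mapsto\int_L\Omega$ is the central charge of a stability condition on $\cF(Y)$.
\end{Cor}
\begin{proof}
Write $Y=X_f$ and $\Omega=e^w\Omega_f$.
Symplectic parallel transport along a path from $f_0$ to $f$ identifies $Y$ with $X$, and so $\cF(Y)$ with $\cF(X)$.
Take $e^w\sigma_f$.
\end{proof}
\begin{Ex}
For the quintic threefold, $\Stab(\cF(X))$ has dimension $b_3(X)=204$.
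By the local Torelli theorem \cite{Gri69}, the map of Theorem~\ref{thm:main} has rank $102$ at every point.
It accounts for the $101$ complex moduli of the quintic and for the scale of the volume form.
\end{Ex}

\appendix
\section{Proof of Lemma \ref{lm:saddle}}\label{app:saddle}
By Theorem~\ref{thm:HKK}, we must deform $\gamma_\xi$ to an arc along which $e^{RP}dx$ has constant argument.

Write $P=u(\xi)-y^2$ near the critical point, with $x=x(y)$ and $x'(0)=e^\alpha/\sqrt\pi$.
No other critical value has the same imaginary part as $u(\xi)$.
So for small $\delta>0$, the function $x(y)$ extends univalently to a neighborhood of the region $\{|\Im y^2|\leq\delta,\ \Re y^2\geq-\delta\}$, and it takes the real axis to $\gamma_\xi$.
At each end, $x$ has a Puiseux expansion beginning with a multiple of $y^{2/n}$.
Hence on this region $\arg x'$ is bounded and $x''/x'=O(1/(1+|y|))$.

Put $y=w/\sqrt R$ and $w=a+ib$, and define
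\[
k(w)=\frac{x'(w/\sqrt R)}{x'(0)},\qquad g(w)=\int_0^we^{-w^2}k(w)\,dw.
\]
Then $e^{RP}dx=(\pi R)^{-1/2}e^{Ru(\xi)+\alpha}\,dg$.
As $R\to\infty$, we have $k\to1$ locally uniformly, and the limits $g_\pm$ of $g$ at the two ends tend to $\pm\sqrt\pi/2$.
So $\theta:=\arg(g_+-g_-)$ tends to $0$.
Consider
\[
p(w)=\Im\big(e^{-i\theta}(g(w)-g_\pm)\big),\qquad \vartheta(w)=\arg\big(e^{-i\theta}g'(w)\big)=-2ab+\arg k(w)-\theta.
\]
The function $p$ is the same for both signs.
Wherever $|\vartheta|\leq\pi/4$ we have $\partial p/\partial b=\Re(e^{-i\theta}g')>0$.
We find, for each real $a$, a vertical interval on which $|\vartheta|\leq\pi/4$ and $p$ changes sign.

Fix a constant $C$ with $|\arg k|+2\leq C$ for all $R$, and then a large constant $a_0$.
Suppose that $|a|\geq a_0$.
On the segment $|b|\leq C/|a|$, the function $\vartheta$ is monotone and takes both values $\pm\pi/4$.
We take the interval between them.
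Integrating to infinity along a curve on which $\Im w^2$ is constant gives
\[
g(w)-g_\pm=-\frac{g'(w)}{2w}\big(1+O(a^{-2})\big),
\]
uniformly in $R$, where the sign is that of $a$.
Since $\arg(\pm w)=O(a^{-2})$, the function $p$ has opposite signs at the two ends of the interval.
For $|a|\leq a_0$ we take the interval $|b|\leq\pi/(16a_0)$.
There $\vartheta\to-2ab$ and $p\to\Im\int_0^we^{-w^2}dw$ uniformly.
So for $R\gg0$ this interval also has the required properties, and at $|a|=a_0$ it is contained in the previous one.

The zeros of $p$ in these intervals form a smooth graph $b=b(a)$ over the real axis.
Along it, $\arg(e^{-i\theta}dg)=\vartheta+\arctan b'(a)$ is a multiple of $\pi$ of absolute value less than $3\pi/4$, so it is zero.
The graph is isotopic to the real axis as a graded arc.
Along its image in the $x$-plane we have $\Im RP+\arg dx=\pi\phi_\xi(R)+\theta$. \qed

\section{Proof of Theorem \ref{thm:generic}}\label{app:generic}
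The argument follows the methods of Abramovich--Polishchuk \cite{AP06} and Langton \cite{Lan75}.
Let $\cO=\C[[\psi]]$ with fraction field $K$, let $\cD=\cD_\cO$, and let $i$ be the inclusion of the special fiber.
Let $\cD_{\mathrm{t}}\subseteq\cD$ be the subcategory generated by $i_*\cD_0$, so that $\cD/\cD_{\mathrm{t}}$ is the category $\cD_K$ of the generic fiber.
We write $E_0=i^*E$ and $E/\psi^k=\Cone(\psi^k\colon E\to E)$, so that $E/\psi=i_*E_0$.
Everything below applies equally to $\C[[\psi^{1/k}]]$.

We first treat a stability condition $\sigma=(Z,\cP)$ on $\cD_0$ which is \emph{rational}, meaning that $Z$ takes values in $\QQ[i]$.
Its heart $\cA=\cP(0,1]$ is noetherian by \cite[Proposition 5.0.1]{AP06}.
Call $E\in\cD$ \emph{flat} if $E_0\in\cA$.
\begin{Lm}\label{lm:heart}
There is a heart in $\cD$ which contains $i_*\cA$, and whose objects without $\psi$-torsion are the flat objects.
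The generic fibers of flat objects form a heart $\cA_K\subseteq\cD_K$.
\end{Lm}
\begin{proof}
For $A,B\in\cA$, the triangle $A[1]\to i^*i_*A\to A$ shows that $\Hom^k(i_*A,i_*B)=\Hom^k(A,B)$ for $k\leq0$.
By \cite[1.3.13--1.3.14]{BBD82}, $\cA_{\mathrm{t}}=\ex{i_*\cA}$ is a heart of $\cD_{\mathrm{t}}$, and $i_*\colon\cA\to\cA_{\mathrm{t}}$ is exact and fully faithful.
Every subobject of $i_*A$ comes from a subobject of $A$, by induction on the length of a filtration with factors in $i_*\cA$.
So $\cA_{\mathrm{t}}$ is noetherian.
The quasi-coherent complexes supported on the special fiber form the ind-completion of $\cD_{\mathrm{t}}$.
They inherit a t-structure with locally noetherian heart $\operatorname{Ind}\cA_{\mathrm{t}}$ \cite[Proposition 2.13]{AGH19}.

The functor $E\mapsto M(E)=\colim_k E/\psi^k$ identifies $\cD$ with the category of those supported complexes $M$ for which the fiber of $\psi\colon M\to M$ lies in $\cD_{\mathrm{t}}$; for $M=M(E)$ this fiber is $E/\psi$.
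To see this, write $\cD$ as the category of perfect modules over a smooth proper dg algebra over $\cO$.
A module is perfect exactly when it is perfect over $\cO$, that is, when it is derived complete with finite-dimensional reduction modulo $\psi$.
The claim is then the equivalence between complete and torsion modules.

For $M=M(E)$, only finitely many of the cohomology objects $H=H^k(M)$ are nonzero, and $\psi$ has noetherian kernel and cokernel on each.
The kernels of the powers of $\psi$ exhaust $H$, so $H=\ker\psi^j+\psi H$ for some $j$.
Then $H_{\mathrm{div}}:=\psi^jH$ is $\psi$-divisible, and $H/H_{\mathrm{div}}\in\cA_{\mathrm{t}}$.
Define
\begin{align*}
\cD^{\leq0}&=\{E \;:\; H^k(M(E))=0\text{ for }k>0,\ H^0(M(E))\text{ is divisible}\},\\
\cD^{\geq1}&=\{E \;:\; H^k(M(E))=0\text{ for }k<0,\ H^0(M(E))\in\cA_{\mathrm{t}}\}.
\end{align*}
There are no nonzero maps from the first class to the second.
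The fiber of $\tau_{\leq0}M\to H^0/H^0_{\mathrm{div}}$ again has noetherian kernels and cokernels for $\psi$ on its cohomology, so it comes from $\cD$ and provides the truncation.
We obtain a bounded t-structure on $\cD$, which extends the one on $\cD_{\mathrm{t}}$ because $M(E)=E[1]$ there.

An object of the heart is an extension of an object $E$, with $M(E)$ divisible and concentrated in degree $0$, by an object of $\cA_{\mathrm{t}}$.
The triangle $E/\psi\to M(E)\to M(E)$ shows that these $E$ are exactly the flat objects.
Since $\cA_{\mathrm{t}}$ is a Serre subcategory of the heart, the t-structure descends to $\cD_K$.
\end{proof}
Put $Z(E_K)=Z(E_0)$.
This is a $0$-charge on $\cA_K$.
\begin{Lm}\label{lm:langton}
The charge $Z$ has the Harder--Narasimhan property on $\cA_K$.
An object of $\cA_K$ is semistable if and only if it has a flat model with semistable special fiber.
\end{Lm}
\begin{proof}
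Let $E$ be flat.
A subobject of $E_K$ extends to a subobject of $E$ with flat quotient, and so specializes to a subobject of $E_0$ with the same charge.
This proves the ``if'' direction.
It also shows that the Harder--Narasimhan polygon of $E_K$ lies in that of $E_0$.
As $Z$ has discrete image, the polygon of $E_K$ is polyhedral on the left.
This implies the Harder--Narasimhan property \cite[\S3]{Bay19}.

Now let $E_K$ be semistable, and suppose that no flat model has semistable special fiber.
Starting from $E^0=E$, let $B^k\subseteq E^k_0$ be the maximal destabilizing subobject, let $Q^k$ be the quotient, and put $E^{k+1}=\ker(E^k\to i_*Q^k)$.
This is again a flat model, and there is an exact sequence
\[
0\to Q^k\to E^{k+1}_0\to B^k\to0.
\]
So the phase of $B^{k+1}$ is at most that of $B^k$, and if they are equal then $B^{k+1}\to B^k$ is injective.
These phases exceed the phase of $E_K$, and $0\leq\Im Z(B^k)\leq\Im Z(E_K)$.
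By discreteness, first the phases and then the charges of the $B^k$ become constant.
After renumbering, all the maps $B^{k+1}\to B^k$ are isomorphisms, and hence so are the maps $Q^k\to Q^{k+1}$.

The object $N_k=E/E^k$ is filtered with factors $i_*Q^0,\dots,i_*Q^{k-1}$.
Multiplication by $\psi$ induces a map $N_k\to N_{k+1}$, given on the factors by these isomorphisms.
It is therefore injective, with image $\psi N_{k+1}$.
So $\colim N_k$ is divisible, and the kernel of $\psi$ on it is $i_*Q^0$.
It is thus of the form $M(Q)$ with $Q$ flat.
The surjections $E/\psi^k\to N_k$ give a map $E\to Q$ whose special fiber is $E_0\to Q^0$.
The fiber of this map is flat with special fiber $B^0$, so it destabilizes $E_K$.
This is a contradiction.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For rational $\sigma$, let $\cP^{\mathrm g}(\phi)$ consist of the objects of $\cD_{\mathrm{gen}}$ which have a model over some $\C[[\psi^{1/k}]]$ with special fiber in $\cP(\phi)$.
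By Lemma~\ref{lm:langton}, the corresponding classes form a slicing over each field $\C((\psi^{1/k}))$, compatibly with field extension.
So $\sigma^{\mathrm g}=(Z,\cP^{\mathrm g})$ is a stability condition on $\cD_{\mathrm{gen}}$, with $\rho(\sigma^{\mathrm g})\geq\rho(\sigma)$.

If $\Hom(E_0,E'_0)=0$, then $\Hom(E_K,E'_K)=0$ by semicontinuity.
So an object with a model whose special fiber lies in $\cP[a,b]$ belongs to $\cP^{\mathrm g}[a,b]$.
It follows that $\sigma\mapsto\sigma^{\mathrm g}$ does not increase Bridgeland's distance between slicings.

Let $Z'$ be rational with $\|Z'-Z\|<\rho(\sigma)/10$.
By \cite[Theorem 7.1]{Bri07}, the slicings of $s_\sigma(Z')$ and $s_{\sigma^{\mathrm g}}(Z')$ are within $1/10$ of $\cP$ and $\cP^{\mathrm g}$, respectively.
So $s_\sigma(Z')^{\mathrm g}$ and $s_{\sigma^{\mathrm g}}(Z')$ have the same central charge, and their slicings are at distance less than $1$.
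By \cite[Lemma 6.4]{Bri07} they are equal.
Thus on the rational points of this neighborhood of $\sigma$, our map agrees with the continuous map $s_{\sigma^{\mathrm g}}\circ\cZ$.
Rational points are dense and $\rho$ is continuous, so these neighborhoods cover $\Stab(\cD_0)$ and the local maps patch.
\end{proof}

\end{document}
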